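\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\boP}{\mathcal{P}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boF}{\mathcal{F}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remarq}{Remark}

\title{Infinitely many minimal hypersurfaces in almost every finite volume
manifold}
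\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Yau's conjecture for almost every conformal perturbation of any
complete metric of finite volume, in dimensions $3$ to $7$: there are infinitely
many embedded minimal hypersurfaces of finite area. Nothing is assumed about the
ends. These hypersurfaces equidistribute, up to a loss of mass at infinity.
There is no loss if the initial metric has Ricci curvature bounded below. They
can be chosen compact if it has pinched negative curvature.
\end{abstract}

\section{Introduction}

A closed Riemannian manifold of dimension $3\le n+1\le 7$ contains many embedded
minimal hypersurfaces. Pitts \cite{Pit} and Schoen and Simon \cite{ScSi} found
one. Yau's conjecture, that there are infinitely many, was proved for generic
metrics by Irie, Marques and Neves \cite{IrMaNe}, and in general by Marques and
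Neves \cite{MaNe} and Song \cite{So1}. Marques, Neves and Song \cite{MaNeSo}
showed that, generically, some sequence of them equidistributes.

Much less is known in a complete non compact manifold $M$ of finite volume.
Collin, Hauswirth, Mazet and Rosenberg \cite{CHMR} found a compact minimal
surface when $M$ is a hyperbolic $3$-manifold. Their idea is to close the ends
in such a way that the areas in a sweep-out stay bounded, to apply min-max in
the closed manifold, and then to keep the surface out of the added part. A first
step there is that a minimal surface crossing a long neck has large area.

For a general $M$, Chambers and Liokumovich \cite{ChLi} obtained one minimal
hypersurface of finite area, possibly non compact (see also \cite{Gro}). Recent
work gives one hypersurface of prescribed mean curvature \cite{Str,CDLZZ}. The
closest results to ours are those of Song \cite{So2}. He proved Yau's conjecture
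for finite volume hyperbolic $3$-manifolds, and when all connected minimal
hypersurfaces of finite area are compact. Among the metrics whose ends are
foliated by hypersurfaces of area tending to zero, he found a dense set for
which the minimal hypersurfaces are dense in $M$. He also pointed out two
obstacles to going further. The bumpy metric theorem fails for non compact
hypersurfaces. And the Weyl law for the widths, which seemed necessary for
equidistribution, fails in many manifolds of finite volume.

We prove Yau's conjecture, and a form of equidistribution, for almost every
metric of finite volume. ``Almost every'' is meant in the spirit of prevalence
\cite{HuSaYo}, as follows. A \emph{system} is a linearly independent sequence
$\Psi=(\psi_k)$ in $C_c^\infty(M)$ such that
\begin{itemize}
\item[(P1)] $\sum_k\sup|\psi_k|<\infty$, and $\sum_k\|\psi_k\|_{C^r(K)}<\infty$
for every $r$ and every compact set $K$;
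\item[(P2)] every function in $C_c(M)$ is a uniform limit of linear combinations
of the $\psi_k$, these combinations being supported in a fixed compact set.
\end{itemize}
Let $Q=[0,1]^\N$, with the product of the Lebesgue measures. For a metric $h$
and $t\in Q$ we write
$$
u_t=\sum_kt_k\psi_k,\qquad h_t=e^{2u_t/n}h .
$$
We say that a family of hypersurfaces of finite area \emph{equidistributes with
mass} $\theta\in[0,1]$ if there are finite sums $V_i$ of its members, with
positive integer coefficients and total area $|V_i|$, such that
$$
\frac1{|V_i|}\int_{V_i}\phi\longrightarrow\frac\theta{\vol(M)}\int_M\phi
\qquad\text{for all }\phi\in C_c(M).
$$
In all our statements, $(M,g)$ is connected, complete, non compact, of finite
volume and of dimension $3\le n+1\le7$.

\begin{thA}
For each $\eps>0$ there is a system $\Psi$, with
$\sum_k\sup(|\psi_k|+|\nabla\psi_k|)\le\eps$, which has the following property.
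Let $h$ be any smooth metric bi-Lipschitz to $g$. Then for almost every $t$,
$(M,h_t)$ contains infinitely many connected, properly embedded minimal
hypersurfaces of finite area. They equidistribute with some mass
$\theta(t)\in[0,1]$.
\end{thA}

If $\theta>0$ the hypersurfaces are dense in $M$. If $\theta=0$, some of them
have almost all their area arbitrarily far out in the ends. The proof of Theorem
A does not use the Weyl law. Under curvature assumptions we can say more.

\begin{thB}
Suppose the Ricci curvature of $g$ is bounded below. Then for every system
$\Psi$, every $h$ bi-Lipschitz to $g$ and almost every $t$, the conclusion of
Theorem A holds with $\theta=1$.
\end{thB}

Here the $\psi_k$ can be multiplied by arbitrarily small constants. So
equidistribution holds for a set of metrics which is dense, for the strong
$C^\infty$ topology, in the bi-Lipschitz class of $g$.

\begin{thC}
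Suppose the sectional curvature of $g$ lies between two negative constants. Then
the system of Theorem A can be chosen so that, for almost every $t$, the compact
embedded minimal hypersurfaces of $(M,g_t)$ equidistribute with mass $1$.
\end{thC}

The proofs follow the plan of \cite{CHMR}: we close the ends at small cost for
the sweep-outs, and then confine the min-max hypersurfaces. An arbitrary end
carries no maximum principle. In its place we differentiate the widths with
respect to the scale of a large compact set. The derivative is the area lying in
that set, so no area escapes for almost every $t$. Gaining compactness for
almost every value of a parameter is an idea of Struwe \cite{Stw}, and reading
the position of a minimal hypersurface from the derivative of a width is the
method of \cite{MaNeSo}. For Theorem C we add the area estimate in long necks.

This requires that the far part of $M$ can be swept out with small area; we then
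say the ends are \emph{narrow}. Otherwise they are \emph{wide}, the widths may
be infinite, and no perturbation is needed.

\begin{thD}
If the ends of $(M,g)$ are wide, then $M$ contains properly embedded minimal
hypersurfaces of arbitrarily small area.
\end{thD}

We do not prove Yau's conjecture for every metric of finite volume. Nor do we
obtain a set of metrics that is generic in the sense of Baire.

Section~\ref{sec:facts} defines the widths and states the known results we use.
Theorem D is proved in Section~\ref{sec:wide}. In Section~\ref{sec:volume} we
show that high widths depend on a compact part of $M$ only through its volume.
In Section~\ref{sec:ends} we close the ends and establish two confinement
principles. Theorems A, B and C follow in Section~\ref{sec:existence}.
Section~\ref{sec:examples} contains examples and questions.

\section{Some facts about the manifolds $M$}
\label{sec:facts}

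We write $|\Sigma|$ for the $n$-dimensional area. Minimal hypersurfaces are
smooth, properly embedded and without boundary. A \emph{domain} is a compact
submanifold of codimension zero, with smooth and possibly empty boundary, of a
Riemannian $(n+1)$-manifold.

There is a smooth proper function $\rho\ge0$ on $M$ with $|\nabla\rho|\le2$. By
the coarea formula it has regular values $r_j\to\infty$ with
$|\{\rho=r_j\}|\to0$. Taking the component of $\{\rho\le r_j\}$ that contains a
base point, we get connected domains $K_j$ with
\begin{equation}\label{eq:exhaustion}
K_j\subset\operatorname{int}K_{j+1},\qquad \bigcup_jK_j=M,\qquad
|\partial K_j|\to0 .
\end{equation}

Let $\Omega$ be a domain. For $E\subset\Omega$, we denote by $P(E)$ the
perimeter of $E$ in the interior of $\Omega$, that is, the area of its reduced
boundary there. Up to a null set, the reduced boundary of a finite Boolean
combination of sets lies in the union of their reduced boundaries.

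A \emph{family} is an $L^1$-continuous map $x\mapsto E_x$, from a finite complex
to the subsets of $\Omega$ of finite perimeter, with no concentration of mass.
This means that the perimeter of $E_x$ in a ball of radius $r$ tends to zero
with $r$, uniformly in $x$ and in the ball. Constant families, small concentric
balls and sublevel sets of a $C^2$ function without critical points have this
property. It is preserved by restriction, diffeomorphisms and finite Boolean
operations. Our constructions use nothing else, so we will not check it again.

A \emph{$p$-sweep-out} is a family parametrized by a double cover
$\widetilde X\to X$, such that the deck transformation sends $E_x$ to
$\Omega\setminus E_x$, and such that the class $w\in H^1(X;\Z_2)$ of the cover
satisfies $w^p\neq0$. We consider the infimum of $\sup_xP(E_x)$ over three
classes of families:
\begin{itemize}
\item over all $p$-sweep-outs, we call it $\omega_p(\Omega)$;
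\item over those for which $\widetilde X=\S^p$ with the antipodal map, we call
it $\sigma_p(\Omega)$;
\item over all paths from $\emptyset$ to $\Omega$, we call it $W(\Omega)$.
\end{itemize}
For a closed connected manifold, $E\mapsto\partial E$ is the universal cover of
the space of boundaries modulo $2$, so $\omega_p$ is the usual $p$-width
\cite{MaNe,IrMaNe}. The three quantities are non decreasing in $\Omega$, since
families can be restricted. They are positive when $\Omega$ is connected, by the
isoperimetric inequality, since some $E_x$ has half the volume.

\begin{lem}\label{lem:glue}
We have $\sigma_p(\Omega)\le pW(\Omega)$. If a closed hypersurface $\Gamma$
divides $\Omega$ into two domains $\Omega_1$ and $\Omega_2$, then
$$
\omega_p(\Omega_1)\le\omega_p(\Omega)\le
\omega_p(\Omega_1)+\sigma_p(\Omega_2)+|\Gamma| .
$$
\end{lem}

\begin{proof}
Let $(E_s)_{s\in[0,1]}$ be a path from $\emptyset$ to $\Omega$. For
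$a=(a_0,\dots,a_p)\in\S^p$, put $s_k=\sum_{i<k}a_i^2$ and form the symmetric
difference
\begin{equation}\label{eq:product}
\Phi(a)=\mathop{\bigtriangleup}_{k\,:\,a_k>0}\big(E_{s_k}\sd E_{s_{k+1}}\big).
\end{equation}
The $k$-th term tends to $\emptyset$ as $a_k\to0$, so $\Phi$ is continuous. We
have $\Phi(a)\sd\Phi(-a)=\Omega$. The reduced boundary of $\Phi(a)$ lies in
those of $E_{s_1},\dots,E_{s_p}$. This proves the first assertion.

Now take a $p$-sweep-out of $\Omega_1$. It remains one over the $p$-skeleton of
$X$, so we may assume $\dim X=p$. Then there is an equivariant map
$\widetilde X\to\S^p$. We compose it with a sweep-out of $\Omega_2$ parametrized
by $\S^p$, and take the union of the sets obtained in $\Omega_1$ and $\Omega_2$.
The perimeter created along $\Gamma$ is at most $|\Gamma|$.
\end{proof}

The numbers
$$
\tau_j=\sup_{l>j}W\big(\overline{K_l\setminus K_j}\big)\in[0,\infty]
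$$
are non increasing. The ends of $M$ are \emph{narrow} if $\tau_j\to0$, and
\emph{wide} otherwise. This depends only on the bi-Lipschitz class of the
metric. We define $\omega_p(M)=\lim_l\omega_p(K_l)$ and
$e_j=\tau_j+|\partial K_j|$. By Lemma~\ref{lem:glue},
\begin{equation}\label{eq:tail}
\omega_p(K_j)\le\omega_p(M)\le\omega_p(K_j)+p\,e_j .
\end{equation}
So the widths are finite when the ends are narrow.

We will use three known results. The first describes the growth of the widths.

\begin{thm}[Gromov, Guth \cite{Gut}; Liokumovich, Marques, Neves \cite{LiMaNe}]
\label{th:weyl}
If $N$ is closed and connected, then $\omega_p(N)\to\infty$. More precisely,
$p^{-\frac1{n+1}}\omega_p(N)\to a(n)\vol(N)^{\frac n{n+1}}$ for a constant
$a(n)>0$.
\end{thm}

Only the first assertion is needed for Theorem A. The next result contains all
the min-max theory we need.

\begin{thm}[Marques, Neves, Song {\cite[Lemma 2]{MaNeSo}}]\label{th:mns}
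Let $N$ be closed and connected, $q\ge m+3$, and let $\gamma$ be a smooth
embedding of $[0,1]^m$ in the space of $C^q$ metrics on $N$. There are
arbitrarily small smooth perturbations $\gamma'$ of $\gamma$ with the following
property. For almost every $t$ and every $p$, there is a sum $V$ of disjoint
closed embedded minimal hypersurfaces of $\gamma'(t)$, with positive integer
coefficients, whose support has Morse index at most $p$, such that
$$
\omega_p(N,\gamma'(t))=|V|,\qquad
\frac\partial{\partial t_k}\,\omega_p(N,\gamma'(t))
=\int_V\frac12\tr_{TV}\frac{\partial\gamma'}{\partial t_k}\quad(1\le k\le m).
$$
\end{thm}

\begin{thm}[Schoen, Simon \cite{ScSi}; Sharp \cite{Sha}]\label{th:compact}
Let $h^m$ be metrics on open sets exhausting $M$, converging to a smooth metric
$h$ in $C^r_{\rm loc}$ for all $r$. In these sets, let $V^m$ be sums of disjoint
minimal hypersurfaces of $h^m$ with positive integer coefficients. Suppose their
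areas, and the indices of their supports, are bounded. Then the area measures of
a subsequence converge on compact sets to that of a locally finite sum, possibly
empty, of disjoint minimal hypersurfaces of $h$ with positive integer
coefficients.
\end{thm}

Sharp states this in closed manifolds, but the proof is local: outside a finite
set the hypersurfaces are locally stable, and isolated singularities of the
limit are removable. It is used in this form in \cite{So2}.

\section{Wide ends contain small minimal hypersurfaces}
\label{sec:wide}

A region that is hard to sweep out cannot be crossed by a hypersurface of small
area. So it can serve as a barrier for minimization. Related constrained
problems appear in \cite{Gro,So2}.

\begin{thD}
If the ends of $(M,g)$ are wide, then $M$ contains properly embedded minimal
hypersurfaces of arbitrarily small area.
\end{thD}

\begin{proof}
Fix $\delta>0$ smaller than $\lim\tau_j$ and than $W(K_1)$. Let
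$\Omega\subset M$ be a domain. For subsets $E,F$ of $\Omega$ of perimeter at
most $\delta/4$, we write $E\sim F$ if they are joined by a path of sets of
perimeter at most $\delta$. This is an equivalence relation. The following is a
simple case of Almgren's interpolation \cite{Alm}.

\begin{claim}\label{cl:interp}
There is $\eta=\eta(\Omega,\delta)>0$ such that $\vol(E\sd F)<\eta$ implies
$E\sim F$.
\end{claim}

\begin{proof}
Choose $r$ so that the geodesic spheres of radius at most $2r$ centered in
$\Omega$ are smooth, with area at most $\delta/8$. Cover $\Omega$ by balls
$B(x_i,r)$, $1\le i\le m$. Put $\eta=\delta r/(8m)$ and $G=E\sd F$. By the
coarea formula there are $r_i\in(r,2r)$ such that $\partial B(x_i,r_i)$ meets
the set of density points of $G$ in area at most $\eta/r$.

Let the balls grow one after the other, from radius $0$ to $r_i$, and let $D_s$
be their union at time $s$. Then
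$$
P(G\cap D_s)\le P(G)+m\eta/r+\delta/8\le3\delta/4 .
$$
Hence $E\sd(G\cap D_s)$ joins $E$ to $F$ with perimeter at most $\delta$.
\end{proof}

Take any $j$ with $|\partial K_j|\le\delta/4$, and $l>j$ such that
$\Omega=\overline{K_l\setminus K_j}$ has $W(\Omega)>\delta$. Let $\boF$ be the
class of sets $E\subset M$ of total perimeter at most $\delta/4$ such that
$$
E\cap K_1\sim\emptyset\ \text{ in }K_1,\qquad
E\cap\Omega\sim\Omega\ \text{ in }\Omega .
$$
It contains $M\setminus K_j$. It contains neither $\emptyset$ nor $M$, because
$W(\Omega)$ and $W(K_1)$ exceed $\delta$. By Claim~\ref{cl:interp} and the lower
semicontinuity of the perimeter, $\boF$ is closed in $L^1_{\rm loc}$. So it has
an element $E$ of least perimeter, and this perimeter lies in
$(0,|\partial K_j|\,]$.

By the claim again, a set of smaller perimeter that differs from $E$ only in a
small ball would belong to $\boF$. So $E$ minimizes the perimeter in small
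balls. As $n\le6$, its boundary is a smooth, properly embedded minimal
hypersurface \cite{Sim}. We conclude since $|\partial K_j|\to0$.
\end{proof}

\begin{remarq}\label{rem:wide}
By the monotonicity formula, minimal hypersurfaces whose areas tend to zero
leave every compact set. So there are infinitely many connected ones, and they
equidistribute with mass $0$.
\end{remarq}

\section{Widths and volume}
\label{sec:volume}

\subsection{Cutting and pasting}

We show that a compact part of a manifold can be exchanged for any other of the
same volume, with little effect on the high widths. The decomposition into cubes
comes from \cite{LiMaNe}. What matters here is that the error does not depend on
the rest of the manifold.

\begin{prop}\label{prop:paste}
Let $K\subset\Omega$ and $K'\subset\Omega'$ be domains with $\vol(K)=\vol(K')$.
Suppose $\Omega\setminus K$ and $\Omega'\setminus K'$ are isometric, possibly
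empty. For each $\lambda>1$ there is $C$, depending only on $\lambda$, $K$ and
$K'$, such that
$$
\omega_p(\Omega)\le\lambda^{6n}\omega_p(\Omega')+C\qquad\text{for all }p.
$$
\end{prop}

\begin{proof}
Let $v$ be the common volume. An $s$-cube is the image of $[0,s]^{n+1}$ under a
smooth embedding whose differential changes lengths by a factor between
$\lambda^{-1}$ and $\lambda$. Divide $K$ and $K'$ into finitely many pieces with
negligible boundaries, each relatively compact in a chart with this distortion.
Now count the cubes of a fine grid that meet a piece, or that lie in its
interior. For small $s$, we find that $K$ is covered by at most
$\lambda^{n+2}vs^{-n-1}$ $s$-cubes, and that $K'$ contains at least
$\lambda^{-n-2}vs^{-n-1}$ $s$-cubes with disjoint interiors.

Hence we can cover $K$ by $\lambda^4s$-cubes $A_1,\dots,A_m$, and find as many
$s$-cubes $A_1',\dots,A_m'$ in $K'$ with disjoint interiors. There are
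diffeomorphisms $F_i:A_i'\to A_i$ with $|dF_i|\le\lambda^6$. The sets
$Z_i=(K\cap A_i)\setminus\bigcup_{k<i}A_k$ partition $K$. For
$E\subset\Omega'$, define
$$
T(E)=(E\setminus K')\cup\bigcup_i\big(Z_i\cap F_i(E\cap A_i')\big)\subset\Omega,
$$
where $E\setminus K'$ is transported by the given isometry. The map $T$ is
continuous and commutes with taking complements. So it sends $p$-sweep-outs to
$p$-sweep-outs. Outside $\Gamma=\partial K\cup\bigcup_i(K\cap\partial A_i)$, the
perimeter of $T(E)$ is at most $\lambda^{6n}P(E)$. We take $C=|\Gamma|$.
\end{proof}

Let us compare a domain with a round sphere of the same volume, in both
directions. We see that Theorem~\ref{th:weyl} holds for every domain. In
particular $\omega_p(M)\to\infty$.

\begin{cor}\label{cor:volume}
Let $h$ and $h'$ be metrics on $M$ with narrow ends. Suppose they agree outside
some $K_j$ and give it the same volume. Then
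$\omega_p(M,h)/\omega_p(M,h')\to1$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:paste} to $K_j\subset K_l$ with the two metrics. Let
$l\to\infty$, then $p\to\infty$, then $\lambda\to1$. Finally exchange $h$ and
$h'$.
\end{proof}

\subsection{Ricci curvature bounded below}

The next estimate is a local form of a result of Glynn-Adey and Liokumovich
\cite{GlLi}, with the cancellation argument of Guth \cite{Gut}. We include a
proof.

\begin{prop}\label{prop:ricci}
Suppose $\Ric\ge-\kappa$ on $M$. Let $\Omega\subset M$ be a domain whose
$1$-neighborhood has volume $V$. Then
$$
W(\Omega)\le C\big(V+V^{\frac n{n+1}}\big),\qquad
\sigma_p(\Omega)\le C\big(V+V^{\frac n{n+1}}p^{\frac1{n+1}}\big),
$$
where $C$ depends only on $n$ and $\kappa$.
\end{prop}

\begin{proof}
In this proof, perimeters of balls and of their subsets are taken in $M$. For
$r\le2$ the Bishop--Gromov inequality gives
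$$
\vol B(x,2r)\le C\vol B(x,r),\quad \vol B(x,r)\le Cr^{n+1},\quad
P(B(x,r))\le\frac Cr\vol B(x,r).
$$

\begin{claim}\label{cl:ball}
If $r\le1$ and $\vol B(x,r)\le v$, there is a path of subsets of $B(x,r)$, from
$\emptyset$ to $B(x,r)$, with perimeters at most $Cv^{\frac n{n+1}}$.
\end{claim}

\begin{proof}
Let $w(y,\rho)$ be the best such bound for $B(y,\rho)$. Cover this ball by at
most $C$ balls $B_i=B(y_i,\rho/2)$ centered in it. Use successively the sets
$B(y,\rho)\cap(B_1\cup\dots\cup B_{i-1}\cup D)$, where $D$ runs through a path
for $B_i$. This gives
$$
w(y,\rho)\le\frac C\rho\vol B(y,\rho)+\max_iw(y_i,\rho/2).
$$
We iterate, starting from $B(x,r)$. All the balls that occur lie in $B(x,2r)$,
so those of radius $\rho$ have volume at most $C\min(v,\rho^{n+1})$. For very
small $\rho$, concentric balls give $w(y,\rho)\le C\rho^n$. Therefore
$$
w(x,r)\le C\sum_{\rho=2^{-k}r}\min(v/\rho,\rho^n)\le Cv^{\frac n{n+1}}.\qedhere
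$$
\end{proof}

Put $v=V/p$. For $x\in\Omega$, let $r(x)$ be the largest $r\le1$ with
$\vol B(x,r)\le v$. Then $1/r(x)\le1+Cv^{-\frac1{n+1}}$. By Vitali's lemma,
$\Omega$ is covered by finitely many balls $B_i=B(x_i,r(x_i))$ such that the
$B(x_i,r(x_i)/3)$ are disjoint. So $\sum\vol B_i\le CV$, and the union $\Gamma$
of the reduced boundaries of the $B_i$ satisfies
$$
|\Gamma|\le C\big(V+V^{\frac n{n+1}}p^{\frac1{n+1}}\big).
$$
Fill the $B_i$ one after the other using Claim~\ref{cl:ball}, and intersect with
$\Omega$. We get a path from $\emptyset$ to $\Omega$ whose sets have perimeter
at most $Cv^{\frac n{n+1}}$ outside $\Gamma$. For $p=1$ this bounds $W(\Omega)$.
In general, the sets \eqref{eq:product} built from this path have perimeter at
most $|\Gamma|+Cp\,v^{\frac n{n+1}}$, which is the bound for $\sigma_p$.
\end{proof}

\begin{cor}\label{cor:weyl}
Let $h$ be bi-Lipschitz to a complete metric of finite volume with Ricci
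curvature bounded below. Then the ends of $(M,h)$ are narrow and
$$
p^{-\frac1{n+1}}\omega_p(M,h)\longrightarrow a(n)\vol(M,h)^{\frac n{n+1}}.
$$
\end{cor}

\begin{proof}
The volume of the $1$-neighborhood of $M\setminus K_j$ tends to zero. So
Proposition~\ref{prop:ricci} gives $\tau_j\to0$. With Lemma~\ref{lem:glue}, it
also gives $\delta_j\to0$ such that
$0\le\omega_p(M,h)-\omega_p(K_j,h)\le\delta_jp^{\frac1{n+1}}$ for all $p$. We
conclude with the Weyl law for $K_j$.
\end{proof}

\section{Min-max hypersurfaces in the ends of $M$}
\label{sec:ends}

In this section the ends are narrow, $h$ is bi-Lipschitz to $g$, and $\Psi$ is a
system. We put
$$
f_p(t)=\log\omega_p(M,h_t),\qquad b_k=\sup|\psi_k| .
$$
The area element of $h_t$ is $e^{u_t}$ times that of $h$. Hence
$|f_p(t)-f_p(t')|\le\sum_kb_k|t_k-t_k'|$, and the gradient
$\nabla f_p=(\partial_kf_p)_k\in\ell^2$ exists almost everywhere on $Q$.

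Let $\boP$ be the set of positive measures on $M$ of mass at most $1$, with the
topology of convergence against $C_c(M)$. It is convex, compact and metrizable.
By (P1) and (P2), the map
$$
\iota:\boP\to\ell^2,\qquad\iota(\mu)=(\mu(\psi_k))_k
$$
is an affine homeomorphism onto its image.

\subsection{Closing the ends}

We will differentiate the widths in closed manifolds and pass to the limit with
the following lemma.

\begin{lem}\label{lem:mazur}
Let $f^m:Q\to\mathbb R$ satisfy $|f^m(t)-f^m(t')|\le2\sum_kb_k|t_k-t_k'|$ and
converge pointwise to $f$. Suppose that for almost every $t$ we have a closed
convex set $C(t)\subset\ell^2$ with $\dist(\nabla f^m(t),C(t))\to0$. Then
$\nabla f(t)\in C(t)$ for almost every $t$.
\end{lem}

\begin{proof}
Consider the product of the indicator of an interval in $t_k$ and a bounded
measurable function of the other variables. Integrating first in $t_k$, we see
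that $\partial_kf^m\to\partial_kf$ when tested against such a product. Since
$|\partial_kf^m|\le2b_k$, it follows that $\nabla f^m\to\nabla f$ weakly in
$L^2(Q;\ell^2)$. By Mazur's lemma there are convex combinations $G_r$ of the
$\nabla f^m$, $m\ge r$, which converge to $\nabla f$ almost everywhere. The
distance to a convex set is a convex function, so $\dist(G_r(t),C(t))\to0$.
\end{proof}

Given $p$ and $t$, we call $\mu\in\boP$ \emph{minimal} if $\omega_p(M,h_t)\,\mu$
is the area measure of a locally finite sum of disjoint connected minimal
hypersurfaces of $h_t$, with positive integer coefficients. These are the
\emph{components} of $\mu$, and they have finite area. The sum may be empty.

\begin{prop}\label{prop:gradient}
For every $p$ and almost every $t$, there is a probability measure $\pi_{p,t}$
on $\boP$, carried by minimal measures, whose barycenter
$\nu_{p,t}=\int\mu\,d\pi_{p,t}(\mu)$ satisfies
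$$
\nabla f_p(t)=\iota(\nu_{p,t}).
$$
\end{prop}

\begin{proof}
We first close $K_j$ with a neck and a cap. The cap plays the role of the solid
tori of \cite{CHMR}. Let $\beta_0$ be the metric induced by $h$ on
$\partial K_j$, and let $\eta>0$ be small. The neck is $\partial K_j\times[0,1]$
with a metric $ds^2+\beta_s$. For $s$ near $0$ this is the metric $h$, written
in normal coordinates outside $K_j$. We then interpolate to
$\beta_s=\eta^2\beta_0$ near $s=1$, keeping the area of each slice at most
$2|\partial K_j|$. The cap is a second copy of $K_j$ with the metric
$\eta^2\tilde h$, where $\tilde h$ is a product near the boundary and induces
$\beta_0$ there.

We obtain a closed manifold $(N_j,h^j)$ containing $(K_j,h)$. Sweep out the neck
by its slices, and then the cap. For small $\eta$ this shows
$W(\overline{N_j\setminus K_j})\le3|\partial K_j|$. By Lemma~\ref{lem:glue},
every metric $\gamma$ on $N_j$ equal to $h^j$ outside $K_j$ satisfies
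\begin{equation}\label{eq:closing}
\omega_p(K_j,\gamma)\le\omega_p(N_j,\gamma)\le
\omega_p(K_j,\gamma)+(3p+1)|\partial K_j| .
\end{equation}

For each $m$, choose $j=j(m)\ge m$ so that $\psi_1,\dots,\psi_m$ are supported
in the interior of $K_j$. On $N_j$ consider the metrics
$$
\gamma(t)=\exp\Big(\frac2n\sum_{k\le m}t_k\psi_k\Big)h^j .
$$
They form an embedded family, because the $\psi_k$ are linearly independent. On
every tangent hyperplane $H$ we have $\frac12\tr_H\partial_k\gamma=\psi_k$.
Choose $\gamma'$ by Theorem~\ref{th:mns}, so close to $\gamma$ that for all $t$,
$H$ and $k\le m$,
$$
\|\gamma'(t)-\gamma(t)\|_{C^m(N_j,h^j)}\le\frac1m,\qquad
\Big|\frac12\tr_H\partial_k\gamma'-\psi_k\Big|\le\frac{b_k}m .
$$
We regard $f^m(t)=\log\omega_p(N_j,\gamma'(t))$ as a function on $Q$. It
satisfies the Lipschitz bound of Lemma~\ref{lem:mazur}. By \eqref{eq:tail},
\eqref{eq:closing} and (P1), it converges to $f_p$.

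For almost every $t$, Theorem~\ref{th:mns} gives hypersurfaces $V^m$ for all
$m$. Let $\mu^m(t)\in\boP$ be the area measure of $V^m$, divided by $|V^m|$ and
restricted to $K_{j(m)}$. The formula for the derivative gives
$$
\|\nabla f^m(t)-\iota(\mu^m(t))\|_{\ell^2}\to0 .
$$
Let $\boL(t)\subset\boP$ be the compact set of limit points of the sequence
$\mu^m(t)$. Since $|V^m|\to\omega_p(M,h_t)$ and the indices are at most $p$,
Theorem~\ref{th:compact} shows that the elements of $\boL(t)$ are minimal. By
Lemma~\ref{lem:mazur}, for almost every $t$ the gradient $\nabla f_p(t)$ lies in
the closed convex hull of $\iota(\boL(t))$. Every point of this hull is the
barycenter of a probability measure on the compact set $\iota(\boL(t))$.
\end{proof}

\subsection{Confinement principles}

So far all the area could have escaped into the ends, leaving $\nu_{p,t}=0$. To
prevent this we choose the system. Passing to a subsequence in
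\eqref{eq:exhaustion}, we may assume that $e_j\le4^{-j}$ for the metric $g$. As
$g$ is complete, we may also assume there are smooth functions $\chi_j$ with
$$
0\le\chi_j\le1,\qquad\chi_j=1\text{ on }K_j,\qquad
\operatorname{supp}\chi_j\subset\operatorname{int}K_{j+1},\qquad
|\nabla\chi_j|\le1 .
$$
Put $a_j=2^{-j-2}\eps$ for $j\ge1$. A system is \emph{adapted} if it contains
all the functions $a_j\chi_j$ and satisfies
$\sum_k\sup(|\psi_k|+|\nabla\psi_k|)\le\eps$.

Such systems exist. Indeed the $\chi_j$ are linearly independent, and on a given
compact set all but finitely many equal $1$. Add countably many functions of
$C_c^\infty(M)$ to get (P2). Extract a basis of the span containing the
$\chi_j$, and multiply its other elements by small constants.

\begin{prop}[Confinement principle I]\label{prop:conf1}
Let $\Psi$ be adapted, and let $c_j>0$ satisfy $2^je_j/c_j\to0$. Then for every
$p$, almost every $t$ and $\pi_{p,t}$-almost every $\mu$,
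$$
\liminf_{j\to\infty}\frac{1-\mu(\chi_j)}{c_j}=0 .
$$
In particular, taking $c_j=1$, we have $\mu(M)=1$.
\end{prop}

\begin{proof}
Here $C$ denotes constants that do not depend on $j$ or $t$. Let $k$ be the
index with $\psi_k=a_j\chi_j$. For $t\in Q$, let $t^0$ and $t^1$ be obtained by
setting $t_k=0$ and $t_k=1$. From $t^0$ to $t^1$, all areas in $K_j$ are
multiplied by $e^{a_j}$. The metrics $h_t$ are uniformly bi-Lipschitz to $g$, so
\eqref{eq:tail} gives
$$
\omega_p(M,h_{t^1})\ge\omega_p(K_j,h_{t^1})=e^{a_j}\omega_p(K_j,h_{t^0})
\ge e^{a_j}\big(\omega_p(M,h_{t^0})-Ce_j\big).
$$
Also $\omega_p(M,h_t)$ is bounded away from $0$. Hence
$f_p(t^1)-f_p(t^0)\ge a_j-Ce_j$ for large $j$. By
Proposition~\ref{prop:gradient}, $\partial_kf_p(t)=a_j\nu_{p,t}(\chi_j)$ almost
everywhere. Integrating over $Q$ we get
$$
\int_Q\big(1-\nu_{p,t}(\chi_j)\big)\,dt\le\frac{Ce_j}{a_j}=o(c_j).
$$
The integrand is non negative. By Fatou's lemma, for almost every $t$,
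$$
\liminf_{j\to\infty}\int\frac{1-\mu(\chi_j)}{c_j}\,d\pi_{p,t}(\mu)=0 .
$$
For each such $t$ we apply Fatou's lemma once more, now to $\pi_{p,t}$.
\end{proof}

Thus for almost every $t$, each width of $(M,h_t)$ is the area of a minimal
hypersurface with multiplicities.

A negatively curved cusp is very long compared with the diameter of its cross
sections. As in \cite{CHMR}, the monotonicity formula then makes it expensive to
cross. This turns the estimate above into compactness.

\begin{prop}[Confinement principle II]\label{prop:conf2}
Suppose the sectional curvature of $g$ lies in $[-b^2,-a^2]$ with $a>0$, and
$h=g$. There is an adapted system such that, for every $p$, almost every $t$ and
$\pi_{p,t}$-almost every $\mu$, all the components of $\mu$ are compact.
\end{prop}

\begin{proof}
We recall the structure of $M$ \cite{Ebe,HeIm}. Outside a compact set it is a
finite union of cusps. Each cusp is a quotient of a horoball. On it, the depth
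$s$ is a $C^2$ function with $|\nabla s|=1$ and with compact connected level
sets $T(s)$. In time $r$, the flow of $\nabla s$ multiplies lengths in $T(s)$ by
a factor between $e^{-br}$ and $e^{-ar}$.

Let $\alpha_j\to0$. In each cusp define $s_j$ by $|T(s_j)|=\alpha_j$. If the
$\alpha_j$ are small and decrease fast enough, then $s_{j+1}\ge s_j+5$, and
$T(s)$ has diameter at most $d_j=4^{-j}$ for $s\ge s_j$. We obtain $K_j$ by
cutting each cusp along a smooth approximation of $T(s_j+\frac12)$. We choose
$\chi_j$ equal to $1$ for $s\le s_j+1$ and to $0$ for $s\ge s_j+3$. Sweeping out
by the $T(s)$ shows $e_j\le C\alpha_j$, which we may assume is at most $4^{-j}$.
Let $\Psi$ be adapted to these $\chi_j$.

\begin{claim}\label{cl:neck}
Let $\Sigma$ be a connected non compact minimal hypersurface of $g_t$. Then for
large $j$, the area of $\Sigma\cap\{\chi_j=0\}$ is at least $c\,4^j\alpha_j$,
where $c>0$ does not depend on $j$.
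\end{claim}

\begin{proof}
We compute with $g$. Since $|\nabla u_t|\le\eps$, the mean curvature of $\Sigma$
for $g$ is bounded. As $\Sigma$ is proper and connected, in some cusp it meets
$T(s)$ for all large $s$. Write $d=d_j$, and let $x\in\Sigma$ have depth in
$[s_j+4,s_j+5]$. Let $\tilde x$ be a lift of $x$ to the universal cover of $M$.
By the monotonicity formula \cite{Sim}, the preimage of $\Sigma$ has area at
least $cd^n$ in $B(\tilde x,d)$.

Suppose a point $y\in M$ has $m\ge1$ lifts in $B(\tilde x,d)$. The slab
$\{s(y)\le s\le s(y)+d\}$ lies within distance $2d$ of $y$, and has volume at
least $cd\alpha_j$. Each of its points has at least $m$ lifts in
$B(\tilde x,3d)$, a ball of volume at most $Cd^{n+1}$. So $m\le Cd^n/\alpha_j$.
It follows that
$$
|\Sigma\cap B(x,d)|\ge c\,\alpha_j .
$$
We can choose $1/(2d)$ such points $x$ whose depths differ by at least $2d$. The
corresponding balls are disjoint and lie in $\{\chi_j=0\}$.
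\end{proof}

Put $c_j=4^j\alpha_j$, so that $2^je_j/c_j\to0$. If a minimal measure $\mu$ has
a non compact component, the claim gives
$1-\mu(\chi_j)\ge\mu(\{\chi_j=0\})\ge c\,c_j$ for all large $j$. By the
confinement principle I, for almost every $t$ these measures form a
$\pi_{p,t}$-null set.
\end{proof}

\section{Existence of infinitely many minimal hypersurfaces}
\label{sec:existence}

We now let $p$ tend to infinity. We keep the notation of
Section~\ref{sec:ends}, and write $\vol_t$ for the volume measure of $h_t$.

\begin{prop}\label{prop:limit}
Suppose the ends are narrow and $\Psi$ is any system. Let $C(t)\subset\boP$ be
closed convex sets such that $\nu_{p,t}\in C(t)$ for every $p$ and almost every
$t$. Then for almost every $t$ there is $c(t)\ge0$ with $c(t)\vol_t\in C(t)$. If
the Ricci curvature of $g$ is bounded below, we can take $c(t)=1/\vol_t(M)$.
\end{prop}

\begin{proof}
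Consider the space of smooth functions $u$ tending to $0$ at infinity, with the
uniform norm. It is separable, and the functions
$$
u\longmapsto\log\frac{\omega_p(M,e^{2u/n}h)}{\omega_p(M,h)}
$$
are $1$-Lipschitz on it and vanish at $0$. So a subsequence converges pointwise
to a function $F$. Put $f(t)=F(u_t)$. By Lemma~\ref{lem:mazur}, for almost every
$t$ there is $\nu\in C(t)$ with $\nabla f(t)=\iota(\nu)$. We fix such a $t$,
with all its coordinates in $(0,1)$.

By (P2) there is an index $i$ with $\vol_t(\psi_i)\neq0$. Fix $k$, and a domain
$K_j$ containing the supports of $\psi_i$ and $\psi_k$. By the implicit function
theorem there is a smooth function $r(s)$, defined near $0$ with $r(0)=0$, such
that the metrics associated with $u_t+s\psi_k$ and $u_t+r(s)\psi_i$ give $K_j$
the same volume. Moreover $r'(0)=\vol_t(\psi_k)/\vol_t(\psi_i)$.
Corollary~\ref{cor:volume} gives
$$
F(u_t+s\psi_k)=F(u_t+r(s)\psi_i).
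$$
Differentiating at $s=0$, we find $\nu(\psi_k)=c\vol_t(\psi_k)$, where
$c=\nu(\psi_i)/\vol_t(\psi_i)$ does not depend on $k$. By (P2), $\nu=c\vol_t$.

If the Ricci curvature is bounded below, Corollary~\ref{cor:weyl} shows that
$f(t)$ equals $\frac n{n+1}\log\vol_t(M)$ up to an additive constant. Since
$\vol_t=e^{(n+1)u_t/n}\vol_h$, we get $\partial_kf=\vol_t(\psi_k)/\vol_t(M)$.
\end{proof}

For a connected minimal hypersurface $\Sigma$ of $h_t$ of finite area, let
$\mu_\Sigma$ be its area measure divided by $|\Sigma|$. Let $\boK(t)$ be the
closed convex hull of all the $\mu_\Sigma$ in $\boP$. A minimal measure of mass
$1$ is a countable convex combination of such measures, so it lies in $\boK(t)$.

In a finite convex combination $\sum\lambda_i\mu_{\Sigma_i}$, we can approximate
the numbers $\lambda_i/|\Sigma_i|$ by rationals and clear denominators.
Therefore, if $\theta\vol_t/\vol_t(M)$ lies in $\boK(t)$, the minimal
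hypersurfaces equidistribute with mass $\theta$.

\begin{proof}[Proof of Theorem A]
If the ends are wide, they are wide for every $h_t$. We take any sufficiently
small system and apply Theorem D and Remark~\ref{rem:wide}.

If they are narrow, we take an adapted system; it does not depend on $h$. By the
confinement principle I, for almost every $t$ the measure $\pi_{p,t}$ is carried
by minimal measures of mass $1$. Hence $\nu_{p,t}\in\boK(t)$. By
Proposition~\ref{prop:limit}, $\boK(t)$ contains a measure $c\vol_t$ for almost
every $t$. This is equidistribution with mass $\theta=c\vol_t(M)\le1$.

Suppose that for such a $t$ there were only finitely many connected minimal
hypersurfaces of finite area. The convex hull of finitely many measures is
closed. So every element of $\boK(t)$ would give mass $1$ to the union of these
hypersurfaces. But $c\vol_t$ gives it mass $0$, a contradiction.
\end{proof}

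\begin{proof}[Proof of Theorem B]
The ends are narrow by Corollary~\ref{cor:weyl}. The set
$$
C(t)=\{0\}\cup\{s\nu:\ s\in[0,1],\ \nu\in\boK(t)\}
$$
is closed and convex, and contains all minimal measures. So it contains the
$\nu_{p,t}$, whatever the system. By Proposition~\ref{prop:limit}, it contains
$\vol_t/\vol_t(M)$ for almost every $t$. This measure has mass $1$, so it lies
in $\boK(t)$. We conclude as for Theorem A.
\end{proof}

\begin{proof}[Proof of Theorem C]
We use the system of Proposition~\ref{prop:conf2}. Let $C(t)$ be the closed
convex hull of the $\mu_\Sigma$ with $\Sigma$ compact. By the two confinement
principles, $\nu_{p,t}\in C(t)$ for almost every $t$. The Ricci curvature is
bounded below, so Proposition~\ref{prop:limit} gives
$\vol_t/\vol_t(M)\in C(t)$ for almost every $t$.
\end{proof}

\begin{remarq}
To obtain infinitely many hypersurfaces in Theorem A, we used the finiteness of
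the volume only through \eqref{eq:exhaustion}. So this conclusion holds for all
complete manifolds with such an exhaustion. They include the manifolds of
sublinear volume growth considered in \cite{ChLi,CDLZZ}. When the volume is
infinite, the constant $c$ is zero.
\end{remarq}

\section{A few examples}
\label{sec:examples}

Theorem B applies to all non compact locally symmetric manifolds of finite
volume in our range of dimensions, whatever their rank. It also applies to
complete Einstein metrics of finite volume.

Theorem C applies to cusped hyperbolic manifolds, such as hyperbolic knot
complements. There the $\chi_j$ can be taken to be translates of a fixed
function of the depth. So for any given $r$ we can make $u_t$ uniformly small in
$C^r$, and $g_t$ then has curvature as close to $-1$ as we like. For almost all
of these metrics, the compact embedded minimal hypersurfaces are dense. In
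particular they go arbitrarily far into every cusp, although each of them is
confined.

Without a curvature bound the widths behave quite differently, as observed in
\cite{PaSw,So2}. Here is a way to see it. The manifold
$(\S^1\times\S^n)\#(\S^1\times\S^n)$ has covers of degree $d\to\infty$ modelled
on expander graphs, and their Cheeger constants are bounded below \cite{Bro}. In
such a cover, a set of half the volume has perimeter at least $cd$, while
$W\le Cd$ by Proposition~\ref{prop:ricci}. Multiply lengths by $(w/d)^{1/n}$.
Both quantities become comparable to $w$, and the volume tends to zero as
$d\to\infty$.

Given numbers $w_i>0$, choose such manifolds $Y_i$ of volume at most $2^{-i}$.
Join them in a chain by very thin tubes of length $1$. The resulting manifold
$M$ is complete and has finite volume. Every $p$-sweep-out contains a set that
bisects $p$ given regions, since otherwise there would be an equivariant map
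$\widetilde X\to\S^{p-1}$. Hence $\omega_p(M)\ge c(w_1+\dots+w_p)$. For $w_i=1$
the ends are wide. For $w_i=i^{-1/2}$ they are narrow, but
$\omega_p(M)\ge c\sqrt p$ and the Weyl law fails.

Can one always take $\theta=1$ in Theorem A, by choosing other hypersurfaces?
Does its conclusion hold on a residual set for the strong $C^\infty$ topology?
And is there a complete metric of finite volume with only finitely many minimal
hypersurfaces of finite area?

\end{document}
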